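\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\He}{\operatorname{He}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tail}{\overline\Phi}

\title[Large deviations of $k$-free numbers]{Large deviations of $k$-free numbers in short intervals and arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how far the Gaussian law for $k$-free numbers in a random interval or progression of length $H$ extends, and what replaces it. When the integers involved are large enough in terms of $H$, it holds up to $(\log H)^{1+o(1)}$ standard deviations and no further. A discrepancy $H^{\alpha/k}$ with $1/2<\alpha<1$ has probability $\exp(-(\log H)^{1/(1-\alpha)+o(1)})$, and the moments are Gaussian up to order $(\log H)^{1+o(1)}$ and no further. We also show that Montgomery's predicted error term $(X/q)^{1/2k+\eps}$ fails for every large modulus $q$ when $\log(X/q)=(\log X)^{\gamma}$ with $0<\gamma<1/2$.
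\end{abstract}

\maketitle

\section{Introduction}

Fix $k\ge2$, and write $\mu_k$ for the indicator of the $k$-free numbers, the positive integers divisible by no $p^k$ with $p$ prime. They have density $\zeta(k)^{-1}$. Their number among $H$ consecutive terms of a progression typically differs from its mean by about $H^{1/2k}$. The moments of this discrepancy have been studied with two questions in mind: how often is it much larger than this, and how large can it be? We answer the first question for discrepancies up to $H^{1/k-\eps}$, and obtain lower bounds for the second.

Throughout the paper
$$
L=\log H,\qquad D=H^{1/k},\qquad H\le X^{1/2}.
$$
Implied constants may depend on $k$ and on fixed parameters such as $\eps$ and $\alpha$. We take $H$ large in terms of these, and $o(1)$ refers to $H\to\infty$. We write $\tail(V)$ for the probability that a standard Gaussian exceeds $V$, and $\fm_\ell$ for its $\ell$-th moment. For a modulus $q$ we put
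\begin{equation}\label{sigma}
\sigma^2=c(q)D,\qquad
c(q)=\frac{2\zeta(1/k-1)}{1/k-1}\,\frac{\varphi(q)}q\prod_{p\nmid q}\Big(1-\frac1p\Big)\Big(1+\frac1p-\frac2{p^k}\Big).
\end{equation}
Statements containing $\pm$ hold for each sign separately.

\subsection{Short intervals}
Here $q=1$ and $H$ is an integer. Choose an integer $n\in[1,X]$ uniformly, denote probability and expectation by $\PP_X$ and $\E_X$, and set
$$
\Delta=\sum_{0\le h<H}\mu_k(n+h)-\frac{H}{\zeta(k)}.
$$
For $k=2$, Hall \cite{Hall1,Hall2} found the variance of $\Delta$ and bounded its higher moments; the range for the variance was much extended in \cite{GMRR}. Nunes \cite{Nunes} proved $\E_X\Delta^\ell\ll_\ell X^\eps D^{\ell/2}$ for $H\le X^{c_k/\ell}$, with an explicit $c_k>0$. Gorodetsky, Mangerel and Rodgers \cite{GMR} then showed that each fixed moment is Gaussian, with a saving $H^{-c/\ell}$ in the error term. Thus $\Delta/\sigma$ is asymptotically normal when $H=X^{o(1)}$.

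These asymptotic results concern a bounded number of standard deviations. Extrapolating from them would give a discrepancy $H^{\eps}\sigma$ a probability of about $\exp(-H^{2\eps}/2)$. The true probability is far larger.

\begin{thm}\label{tails}
Fix $0<\eps<1$.

{\rm(i)} There is $\delta=\delta_k>0$ such that, for $0\le V\le\min\big(L^{1-\eps},\delta\sqrt{(\log X)/L}\big)$,
$$
\PP_X(\pm\Delta>V\sigma)=\tail(V)\left(1+O\Big((1+V)\Big(\frac1L+\sqrt{\frac L{\log X}}\Big)\Big)\right).
$$

{\rm(ii)} Fix $1/2\le\alpha<1$ and suppose that $\log X\ge L^{\max(3,1/(1-\alpha))+\eps}$. If $V\ge L$ and $V\sigma=D^{\alpha+o(1)}$, then
$$
\PP_X(\pm\Delta>V\sigma)=\exp\big(-L^{1/(1-\alpha)+o(1)}\big).
$$
\end{thm}

So the tail has three parts. It is Gaussian until $V$ is about $\log H$. It stays at $\exp(-L^{2+o(1)})$ from there until $V=H^{o(1)}$. After that it decreases only quasi-polynomially. The moments have a corresponding threshold.

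\begin{thm}\label{moments}
There is $\delta=\delta_k>0$ such that for each $0<\eps<1$ the following holds with some $\eta=\eta_{k,\eps}>0$. Uniformly for $1\le\ell\le L^{1-\eps}$ and $H^\ell\le X^\delta$,
\begin{equation}\label{mom}
\E_X\Delta^\ell=\sigma^\ell\big(\fm_\ell+O(H^{-\eta}\sqrt{\ell!})\big).
\end{equation}
On the other hand, if $\log X\ge L^4$ and $\ell\ge L^{1+\eps}$ is even, then $\E_X\Delta^\ell\ge(H^\eta\sigma)^\ell$.
\end{thm}

For even $\ell$ we have $\fm_\ell\asymp\ell^{-1/4}\sqrt{\ell!}$, so \eqref{mom} is an asymptotic formula, with a power saving independent of $\ell$.

We do not prove a central limit theorem for $H=X^\vartheta$ with $\vartheta>0$ fixed. In that case Theorem \ref{tails} only shows that the distribution function is within $O(\sqrt\vartheta)$ of the Gaussian one.

\subsection{Arithmetic progressions}
Now let $H=X/q$ and, for $(a,q)=1$,
$$
E(X,q,a)=\sum_{\substack{n\le X\\ n\equiv a\ (\mathrm{mod}\ q)}}\mu_k(n)-AH,\qquad A=\prod_{p\nmid q}(1-p^{-k}).
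$$
In this setting $\PP_X$ and $\E_X$ refer to a uniformly chosen reduced class $a$, and $\Delta=E(X,q,a)$. As usual, $\omega$ counts distinct prime factors.

\begin{thm}\label{AP}
Theorems \ref{tails} and \ref{moments} hold for arithmetic progressions, uniformly over all moduli with $\omega(q)\le L$.
\end{thm}

The condition holds for prime $q$, and for every $q\le X^{1-\eps}$ once $X$ is large. For fixed $\ell$ we therefore get the asymptotic formula in Nunes's Conjecture 1.1 of \cite{Nunes}, for large $X$. One clause of that conjecture needs amending: the coefficient of an even moment has order $(\varphi(q)/q)^{\ell/2}$, and is not bounded below. It is remarked in \cite{GMR} that the method there adapts to progressions, so the main point of Theorem \ref{AP} is its range.

Montgomery predicted, for $k=2$, that $E(X,q,a)\ll(X/q)^{1/2k+\eps}$; see \cite{Croft}. Le Boudec \cite{LeBoudec} noted that no range had been specified and questioned the bound for $q$ very close to $X$. He proposed instead
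\begin{equation}\label{LB}
E(X,q,a)\ll X^\eps(X/q)^{1/2k},
\end{equation}
which is stated for all $k$ in \cite{Nunes}. We show that the original bound is indeed false, with no restriction on the modulus.

\begin{thm}\label{omega}
Fix $0<\gamma<1$ and $\eps>0$. Let $X\to\infty$ with $\log(X/q)=(\log X)^{\gamma+o(1)}$. Then eventually
$$
\max_{(a,q)=1}\ \pm E(X,q,a)\ge(X/q)^{(1-\gamma)/k-\eps}.
$$
The same holds for intervals of length $H$ with $\log H=(\log X)^{\gamma+o(1)}$.
\end{thm}

This does not contradict \eqref{LB}. It does show that $X^\eps$ cannot be replaced there by $\exp((\log X)^{1/2-\eps})$. For the largest counts of squarefree numbers in intervals whose position is unrestricted, see \cite{vDT}.

\subsection{The random sieve}
The sums of singular series in \cite{Hall2,Nunes} are, up to normalization, the moments of one random variable. We work with that variable directly. Let $\PP$ be the uniform probability measure on
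$$
\Omega=(0,1]\times\prod_{p\nmid q}\Z/p^k\Z,
$$
with points $(u,\xi)$ and expectation $\E$. Put $f(h)=1$ if $h\not\equiv\xi_p\pmod{p^k}$ for all $p\nmid q$, and $f(h)=0$ otherwise. Define
\begin{equation}\label{model}
\Delta=\sum_{0<h+u\le H}f(h)-AH.
\end{equation}
This agrees with our earlier notation once $\PP_X$ is viewed as a measure on $\Omega$. For intervals, take $\xi_p=-n$ and let $u$ be uniform and independent of $n$. For progressions, take $1\le a\le q$, $u=a/q$ and $\xi_p=-aq^{-1}$.

Our Gaussian estimates and upper bounds all come from the following theorem. In it $\He_\ell$ is the Hermite polynomial defined by $e^{zx-z^2/2}=\sum_\ell\He_\ell(x)z^\ell/\ell!$.

\begin{thm}\label{key}
Suppose that $\omega(q)\le L$.

{\rm(i)} Fix $1/2\le\alpha<1$. There is $C>0$ such that, for all $t\ge e^8$,
$$
\PP\big(|\Delta|>D^\alpha\exp(Ct^{1-\alpha}\log L)\big)\le2e^{-t}.
$$

{\rm(ii)} Fix $0<\eps<1$. There are $\eta>0$ and a decomposition $\Delta=S+R$ such that $\sigma_S:=(\E S^2)^{1/2}=\sigma(1+O(D^{-\eta}))$ and
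\begin{align}
|\E\He_\ell(S/\sigma_S)|&\le D^{-\ell/3000}\qquad(1\le\ell\le L^2),\label{herm}\\
\PP(|R|>D^{1/2-\eta})&\le4\exp(-L^{2-\eps}).\label{Rtail}
\end{align}
\end{thm}

The exponent $1/(1-\alpha)$ has a simple explanation. With probability about $e^{-ky}$, the classes $\xi_p$ for $p\le y$ all come from one small integer. The terms of the inclusion--exclusion formula indexed by $y$-smooth $d\le D$ then stop behaving independently. For $y=L^{1/(1-\alpha)}$ there are $D^{\alpha+o(1)}$ such terms.

To show that no likelier event has the same effect, we use the level-$d$ inequality of Keller, Lifshitz and Marcus \cite{KLM}, which Green and Sawhney \cite{GS} have applied to a different arithmetic problem. The variable $S$ omits the $d$ with a large smooth part. Its moments remain Gaussian to order $L^2$, which by Theorem \ref{moments} is false for $\Delta$ itself. As in \cite{MV,GMR,BK}, these moments lead to counting vanishing sums of fractions. We need a saving exponential in the number of fractions, and get it by an encoding argument.

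\subsection{Other arithmetic functions}
For the primes, Gaussian moments are known conditionally \cite{MS}, and Maier \cite{Maier} found irregularities caused by small primes. Our lower bound follows his idea of fixing residue classes. The use of a Mellin transform to detect the resulting oscillation is in the spirit of \cite{FGHM,GSunc}. Smooth numbers play a similar role in the large values of character sums \cite{GSchar}.

\subsection*{Plan of the paper}
Section \ref{prep} collects the auxiliary results. In Section \ref{proofs} we prove Theorem \ref{key} and then the other theorems.

\section{Preparatory results}\label{prep}

\subsection{Expanding $\Delta$}
The letters $d,m,m',s,v$ denote squarefree positive integers coprime to $q$. We write $d^k\mid h-\xi$ if $h\equiv\xi_p\pmod{p^k}$ for every $p\mid d$. For an integrable real function $w$ of finite total variation $\TV(w)$, put
$$
\Delta(w)=\sum_hw(h+u)f(h)-A\int w,\qquad
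r_d(w)=\sum_{d^k\mid h-\xi}w(h+u)-\frac1{d^k}\int w.
$$
Thus $\Delta=\Delta(w_0)$ with $w_0=\one_{(0,H]}$. Comparing a sum with an integral gives
\begin{equation}\label{rd}
|r_d(w)|\le\TV(w),\qquad \sum_{d^k\mid h-\xi}|w(h+u)|\le\frac1{d^k}\int|w|+\TV(w).
\end{equation}
By inclusion--exclusion, $\Delta(w)=\sum_d\mu(d)r_d(w)$. The series converges absolutely in $L^1$, and still does so when $u$ and finitely many $\xi_p$ are fixed. If $(d,m)=1$, then
\begin{equation}\label{avg}
\text{the average of $r_{dm}(w)$ over $(\xi_p)_{p\mid m}$ is $m^{-k}r_d(w)$.}
\end{equation}
Finally, if $p\mid v$ and $Z\ge1$, then pairing $s$ with $sp$ gives
\begin{equation}\label{pair}
\Big|\sum_{s\mid v,\ s>Z}\mu(s)\Big|\le\#\{s\mid v/p:\ s\le Z<sp\}.
\end{equation}
For $v=1$ the sum on the left is empty.

The following calculation is standard; compare \cite{HS,Hall1,GMR}.

\begin{lem}\label{var}
If $\omega(q)\le L$, then $\E\Delta^2=\sigma^2+O(D^{1-1/8k})$ and $\sigma=D^{1/2+o(1)}$.
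\end{lem}

\begin{proof}
Write $r_d=r_d(w_0)$ and $\psi(x)=\{x\}(1-\{x\})$. The variable $r_d+H/d^k$ has mean $H/d^k$ and its values lie in a set of two consecutive integers. So $\E r_d^2=\psi(H/d^k)$. If $d=(d_1,d_2)$, then \eqref{avg} gives $\E r_{d_1}r_{d_2}=(d^2/d_1d_2)^k\E r_d^2$. These covariances are summable, and hence
$$
\E\Delta^2=\sum_d\nu(d)\psi(H/d^k),\qquad \nu(d)=\prod_{p\nmid dq}(1-2p^{-k}).
$$
We have $\sum_d\nu(d)d^{-z}=\zeta(z)\mathcal H(z)$, where
$$
\mathcal H(z)=\prod_{p\mid q}(1-p^{-z})\prod_{p\nmid q}(1-2p^{-k}+2p^{-k-z}-p^{-2z}).
$$
At $z=3/4$ the absolute values of the terms of this Dirichlet series have sum $H^{o(1)}$. Therefore $\sum_{d\le x}\nu(d)=\mathcal H(1)x+O(x^{3/4}H^{o(1)})$. Bound the terms $d\le D^{1-1/8k}$ trivially, and apply partial summation to the others, using $|\psi'|\le1$. The result is
$$
\E\Delta^2=\mathcal H(1)\int_0^\infty\psi(H/x^k)\,dx+O(D^{1-1/8k}+D^{7/8+o(1)}).
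$$
The formula $\int_0^\infty\psi(x)x^{-z-1}dx=2\zeta(z-1)/(z(z-1))$, valid for $0<z<1$, identifies the main term with \eqref{sigma}. The last claim follows from $c(q)\asymp\varphi(q)/q\gg1/\log L$.
\end{proof}

\subsection{Tuples of $k$-free numbers}
We compare $\PP_X$ with $\PP$, keeping track of the order of the moment. Put $\kappa=1/(12k+18)$.

\begin{lem}\label{transfer}
Let $g$ depend only on $u$ and $(\xi_p)_{p\mid v}$. Suppose that, for each $\xi$, we have $\sup|g|+\TV(g)\le G$ as a function of $u$. Then, uniformly in $q$ and $j\ge0$,
$$
\E_X(g\Delta^j)-\E(g\Delta^j)\ll Gv^k(8H)^{j+1}X^{-\kappa}.
$$
\end{lem}

\begin{proof}
Consider an event that prescribes $\xi$ modulo $v^k$ and confines $u$ to an interval. Its two probabilities differ by $O(1/X)$ for intervals and by $O(2^{\omega(q)}/\varphi(q))$ for progressions. In the latter case $q\ge X^{1/2}$. So in both cases partial summation gives
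\begin{equation}\label{basic}
\E_Xg-\E g\ll Gv^kX^{-1/3}.
\end{equation}

By \eqref{model}, $\Delta^j$ is a linear combination of products $\one_{u\le u_0}f(h_1)\cdots f(h_i)$ with $i\le j$ and $0\le h_l\le H$. The absolute values of the coefficients sum to at most $(2H+1)^j$. Fix one product, and let $P=X^{2\kappa}$.

The event that $p^k\mid h_l-\xi$ for some $l$ and some $p>P$ has $\PP$-probability $O(j/P)$. Its $\PP_X$-probability is $O(jH(\log X)/P)$, since only $O(X/P)$ integers up to $2X$ have such a divisor $p^k$. Outside this event $f(h_1)\cdots f(h_i)=\one_{b=1}$, where $b$ is the product of the primes $p\le P$ with $p^k\mid h_l-\xi$ for some $l$. By \eqref{pair},
$$
\one_{b=1}=\sum_{d\le P}\mu(d)\one_{d\mid b}+O\Big(\sum_{P<d\le P^2}\one_{d\mid b}\Big).
$$
The event $d\mid b$ depends only on $\xi$ modulo $d^k$ and has $\PP$-probability at most $j^{\omega(d)}d^{-2}$. Also
$$
\sum_{d>P}j^{\omega(d)}d^{-2}\le P^{-1/2}\prod_p(1+jp^{-3/2})\le e^jP^{-1/2}.
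$$
Apply \eqref{basic} to each term of the main sum and of the majorant. The error for our product is
$$
\ll G\big(jHP^{-1}\log X+e^jP^{-1/2}+v^kP^{2k+2}X^{-1/3}\big).
$$
As $P^{2k+2}X^{-1/3}=P^{-1}$, the lemma follows.
\end{proof}

\subsection{A concentration inequality}
A square-integrable function $F$ of independent coordinates $\xi_p$ has an orthogonal decomposition $F=\sum_mF_m$, the Efron--Stein decomposition. Here $F_m$ depends only on the $\xi_p$ with $p\mid m$ and has mean zero in each of them. We put
$$
\|F\|_{(\Lambda)}^2=\sum_m\Lambda^{\omega(m)}\|F_m\|_2^2.
$$
To \emph{restrict} a function on a set of primes is to fix the corresponding coordinates.

\begin{lem}[{\cite[Theorem 1.4]{KLM}}]\label{leveld}
There is an absolute constant $C_0$ with the following property. Let $g$ be a $\{0,1\}$-valued function with mean $\varrho>0$ on a finite product of finite probability spaces. Suppose that, for every $i$, every restriction of $g$ on $i$ coordinates has mean at most $2^i\varrho$. Then
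$$
\sum_{\omega(m)=j}\|g_m\|_2^2\le\varrho^2\Big(\frac{C_0\log(1/\varrho)}j\Big)^j\qquad\Big(1\le j\le\frac14\log\frac1\varrho\Big).
$$
\end{lem}

In \cite{KLM} the factors are identical. To reduce to that case, replace each factor by the product of all of them and compose $g$ with the projections.

For $t\ge1$, call a set $B$ of primes not dividing $q$ \emph{admissible} if $\#B\le3t$ and $B$ contains all such primes up to $t$.

\begin{lem}\label{pin}
Let $F$ be a bounded real function of $\xi$, and let $\Lambda\ge e^4$. Suppose that every restriction of $F$ on an admissible set can be written as $F'+F''$ with $\|F'\|_{(\Lambda)}+\|F''\|_\infty\le K$. Then
$$
\PP\big(|F|>2Ke^{C_0t/\Lambda}\big)\le2e^{-t}.
$$
\end{lem}

\begin{proof}
The hypothesis passes to the conditional expectation of $F$ given $(\xi_p)_{p\le P}$, for any $P\ge t$. By martingale convergence we may thus assume that there are finitely many coordinates.

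Suppose that the event $F>\lambda$ has probability greater than $e^{-t}$. First fix the coordinates $p\le t$ so that its conditional probability still exceeds $e^{-t}$. Among all further restrictions, on $i\ge0$ coordinates say, choose one maximizing $2^{-i}$ times the conditional probability. Then $2^i\le e^t$, so the set of all fixed primes is admissible.

The restricted indicator $g$ of our event has mean $\varrho\ge e^{-t}$. By maximality it satisfies the hypothesis of Lemma \ref{leveld}. The levels $j>\frac14\log(1/\varrho)$ contribute at most $\varrho\|g\|_2^2=\varrho^2$ to $\|g\|_{(1/\Lambda)}^2$, because $\Lambda\ge e^4$. Since $j^j\ge j!$, we get
$$
\|g\|_{(1/\Lambda)}^2\le\varrho^2(1+e^{C_0t/\Lambda}).
$$
Now Cauchy--Schwarz gives
$$
\lambda\varrho<\E\big((F'+F'')g\big)\le\|F'\|_{(\Lambda)}\|g\|_{(1/\Lambda)}+\varrho\|F''\|_\infty\le2K\varrho e^{C_0t/\Lambda}.
$$
So $\lambda<2Ke^{C_0t/\Lambda}$. The same argument applies to $-F$.
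\end{proof}

We now check the hypothesis for our sieve. The large divisors composed of fixed primes are too numerous to be treated one by one, and we use \eqref{pair} for them.

\begin{lem}\label{restricted}
Let $\TV(w)\le4$ and $\int|w|\le Y^k$, where $1\le Y\le Z$. Let $\cD$ be a set of integers $d\le Z$, and put
$$
F=\Delta(w)-\sum_{d\in\cD}\mu(d)r_d(w).
$$
Fix $0<\beta<1$ and let $1\le\Lambda\le t$. For any fixed $u$, every restriction of $F$ on an admissible set $B$ is of the form $F'+F''$ with
$$
\|F'\|_{(\Lambda)}+\|F''\|_\infty\ll Z^\beta e^{O(t^{1-\beta})}+\Sigma.
$$
Here, with $b=\prod_{p\in B}p$,
$$
\Sigma=\sum_{s\mid b}\ \sum_{(m',b)=1}\frac1{m'^2}\Bigg(\sum_{\substack{(m,bm')=1\\ smm'\notin\cD}}\Lambda^{\omega(m)}\min\Big(1,\frac Y{sm}\Big)^2\Bigg)^{1/2}.
$$
\end{lem}

\begin{proof}
We have $F=\sum_{d\notin\cD}\mu(d)r_d(w)$. Let $F'$ consist of the terms with $(d,b)\le Z$, and $F''$ of the others. Since $\#B\le3t$,
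\begin{equation}\label{rankin}
\sum_{s\mid b}\min(1,Z/s)\le Z^\beta\prod_{p\in B}(1+p^{-\beta})\le Z^\beta e^{O(t^{1-\beta})}.
\end{equation}

In $F''$ the condition $d\notin\cD$ is automatic. So the primes outside $B$ can be summed out, and they contribute factors in $[0,1]$. This gives
$$
|F''|\le\sum_h|w(h+u)|\,\Bigg|\sum_{\substack{s\mid b,\ s>Z\\ s^k\mid h-\xi}}\mu(s)\Bigg|+\sum_{s\mid b,\ s>Z}\frac{Y^k}{s^k}.
$$
By \eqref{pair} and \eqref{rd}, the first sum is at most
$$
\sum_{p\in B}\ \sum_{\substack{s\mid b/p\\ s\le Z<sp}}\ \sum_{(sp)^k\mid h-\xi}|w(h+u)|\ll t\,\#\{s\mid b:s\le Z\}.
$$
Both sums are therefore $\ll Z^\beta e^{O(t^{1-\beta})}$ by \eqref{rankin}.

By \eqref{avg}, the components of $F'$ are
$$
F'_m=\sum_{s\mid b,\ s\le Z}\ \sum_{\substack{(m',bm)=1\\ smm'\notin\cD}}\frac{\mu(smm')}{m'^k}\,\big(r_{sm}(w)\big)_m.
$$
With $u$ and the coordinates in $B$ fixed, \eqref{rd} shows that $r_{sm}(w)$ is bounded by $4$ and has $L^1$ norm $\ll(Y/sm)^k+m^{-k}$. Hence
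$$
\|r_{sm}(w)\|_2^2\ll\min(1,Y/sm)^2+m^{-2}.
$$
Apply the triangle inequality in $s$ and $m'$. The first term gives $\Sigma$. The second gives $O(\#\{s\mid b:s\le Z\})$, because $\prod_{p>t}(1+\Lambda p^{-2})\ll1$. Another use of \eqref{rankin} completes the proof.
\end{proof}

\subsection{Vanishing sums of fractions}
Let $\theta>0$ be small and fixed. Call a prime \emph{large} if it exceeds $L^{1/\theta}$, and let $d^\flat$ be the product of the prime factors of $d$ that are not large. Put
\begin{equation}\label{defD}
Z=D^{1+\theta},\qquad \cD=\{d\le Z:\ d^\flat\le D^\theta\}.
\end{equation}
Let $\cR$ be the set of fractions $a/d^k$ with $d\in\cD$ and $0<|a|\le D^{2k\theta}$. The set $\cD$ is closed under taking divisors. So each element of $\cR$ has a unique such representation with $p^k\nmid a$ for all $p\mid d$, and we always use this one.

In a tuple $(\rho_1,\dots,\rho_\ell)$, call $\{i,j\}$ an \emph{isolated pair} if $\rho_i+\rho_j=0$ and no other entry equals $\pm\rho_i$.

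\begin{lem}\label{count}
Let $\theta$ be small enough in terms of $k$, and let $1\le\ell\le L^2$. There are at most $D^{(1/2-1/2000)\ell}$ tuples in $\cR^\ell$ with sum zero and no isolated pair.
\end{lem}

\begin{proof}
In this proof the constants in $O(\theta)$ depend only on $k$. Write $\rho_i=a_i/d_i^k$, and let $P$ be the least common multiple of the $d_i$. As the sum vanishes, each prime factor of $P$ divides at least two of the $d_i$. Thus $P\le Z^{\ell/2}$.

Each $d_i$ has at most $J=\theta\log Z/\log L$ large prime factors. An integer up to $Z^{\ell/2}$ has at most $\ell J$ large prime factors, and we can select at most $J$ of them in at most
\begin{equation}\label{select}
(\ell J+1)^J\le L^{3J}\le D^{6\theta}
\end{equation}
ways. There are $D^{O(\theta)}$ choices for $a_i$ and $d_i^\flat$. Consequently
\begin{equation}\label{givenP}
\text{each value of $P$ arises from at most $D^{O(\theta)\ell}$ tuples.}
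\end{equation}

For $i\ne j$, let $g_{ij}$ be the product of the large primes that divide $d_i$ and $d_j$, divide no other $d_l$, and do not divide $a_ia_j$. Put $g_i=\prod_{j\ne i}g_{ij}$. Call $i$ \emph{good} if $g_i\ge D^{0.9}$.

A prime factor of $P$ that divides no $g_{ij}$ is not large, or divides some $a_i$, or divides at least three of the $d_i$. Hence
$$
P^2\le\prod_ig_i\,d_i^\flat\,a_i^2\,(d_i/g_i)^{2/3},\qquad\text{so}\qquad P\le D^{(1/3+O(\theta))\ell}\prod_ig_i^{1/6}.
$$
If at most half of the indices are good, then $P\le D^{(1/2-1/120+O(\theta))\ell}$, and \eqref{givenP} gives an acceptable count. From now on, assume that more than half are good.

Suppose that $g=g_{ij}>1$. Then $\rho_i+\rho_j\ne0$, since otherwise $\{i,j\}$ would be isolated. The denominator of $\rho_i+\rho_j$ is coprime to $g$, because those of all the other entries are. So $g^k$ divides the nonzero integer $a_i(d_j/g)^k+a_j(d_i/g)^k$. It follows that $g^{2k}\le2D^{2k\theta}Z^k$, and therefore
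$$
g_{ij}\le D^{0.6}.
$$
For good $i$ we can thus split the indices $j\ne i$ into two sets, on each of which the product of the $g_{ij}$ is at least $D^{0.15}$.

Give all the indices independent uniform colours from $\{0,1,2\}$. Put
$$
b_i=\prod_{j\ne i\text{ of colour }0}g_{ij},\qquad e_i=\prod_{j\ne i\text{ of colour }2}g_{ij}.
$$
Let $i$ be good. By symmetry, with probability at least $1/3$ colour $0$ receives at least a third of $\sum\log g_{ij}$ over the first set. The same holds for colour $2$ and the second set. These events are independent of each other and of the colour of $i$. So some colouring admits a set $I$ of at least $\ell/54$ indices of colour $1$ with
$$
b_i,\ e_i\ge D^{1/20}\qquad(i\in I).
$$

We count the tuples by recording the following data, in order.

\emph{Step 1.} Record the colouring, the set $I$, all the $a_i$ and $d_i^\flat$, and powers of two $E_i$ with $E_i\le e_i<2E_i$ for $i\in I$. There are $D^{O(\theta)\ell}$ possibilities.

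\emph{Step 2.} The $e_i$ with $i\in I$ are pairwise coprime. Record the integer $P'=P/\prod_{i\in I}e_i$. There are at most $Z^{\ell/2}/\prod_{i\in I}E_i$ possibilities.

\emph{Step 3.} Record $(d_j,P')$ for all $j$, and $b_i$, which divides $P'$, for $i\in I$. By \eqref{select} there are $D^{O(\theta)\ell}$ possibilities. We now know $d_j$ for every $j$ of colour $0$, and $d_i/e_i$ for every $i\in I$.

\emph{Step 4.} Record $e_i$ for $i\in I$. For each $p\mid b_i$ we know the unique $j\ne i$ with $p\mid d_j$, and it has colour $0$. In the congruence
$$
a_i\Big(\frac{d_j}p\Big)^k+a_j\Big(\frac{d_i}{pe_i}\Big)^ke_i^k\equiv0\pmod{p^k}
$$
all the factors are units, and all except $e_i$ are known. This leaves at most $k$ classes for $e_i$ modulo $p^k$. So the number of possibilities for $e_i$ is at most
$$
k^J(1+E_i/b_i^k)\le3k^JE_iD^{-1/20}.
$$

These data determine $P$. By \eqref{givenP}, the number of tuples is at most $D^{(1/2-1/1080+O(\theta))\ell}$, which is acceptable for small $\theta$.
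\end{proof}

\subsection{From Hermite moments to tails}
The second part of the next lemma is an instance of Cram\'er's method of tilting.

\begin{lem}\label{cramer}
Let $N\ge2$ be even and $0<\tau\le N^{-2}$. Let $\cY$ be a bounded real random variable with $|\E\He_j(\cY)|\le\tau^j$ for $1\le j\le N$. Then
\begin{align}
\E\cY^\ell&=\fm_\ell+O(\ell\tau\sqrt{\ell!})&&(1\le\ell\le N),\label{cr1}\\
\PP(\cY>V)&=\tail(V)\big(1+O((1+|V|)N^{-1/2})\big)&&(V\le\sqrt N/400).\label{cr2}
\end{align}
\end{lem}

\begin{proof}
The first claim follows from $x^\ell=\sum_j\binom\ell j\fm_{\ell-j}\He_j(x)$ and $\fm_{\ell-j}\le\sqrt{\ell!}$.

For the second we may assume that $N$ is large. Put $M=10\sqrt N$ and $T=\sqrt N/100$. By \eqref{cr1}, $\E(\cY/M)^N\ll10^{-N}$. For complex $z$ with $|z|\le T$, let
$$
Q_z(x)=\sum_{j\le N}\He_j(x)z^j/j!.
$$
If $|x|\le M$, Cauchy's estimates on the circle of radius $eT$ give $Q_z(x)=e^{zx-z^2/2}+O(e^{-N/2})$. If $|x|>M$, then $|\He_j(x)|\le(|x|+\sqrt j)^j\le(2|x|)^j$, so $|Q_z(x)|\le(x/M)^Ne^{N/5}$. Hence
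$$
g(z):=e^{-z^2/2}\,\E\big(e^{z\cY}\one_{|\cY|\le M}\big)=\E Q_z(\cY)+O(e^{-N/2})=1+O(1/N).
$$
It follows that $g'(z)\ll1/N$ for $|z|\le T/2$.

Let $0\le V\le T/4$, and let $\mathbb Q$ be the probability measure with density $e^{V\cY-V^2/2}\one_{|\cY|\le M}/g(V)$. Under $\mathbb Q$, the characteristic function of $\cY-V$ is
$$
e^{-x^2/2}\,\frac{g(V+ix)}{g(V)}=e^{-x^2/2}\big(1+O(|x|/N)\big)\qquad(|x|\le T/4).
$$
By Esseen's smoothing inequality \cite[XVI.3]{Feller}, its distribution function is within $O(N^{-1/2})$ of the standard normal one. The function $e^{-Vx}\one_{x>0}$ has variation at most $2$, so
$$
\PP(V<\cY\le M)=g(V)e^{-V^2/2}\,\E_{\mathbb Q}\big(e^{-V(\cY-V)}\one_{\cY>V}\big)=\tail(V)+O(e^{-V^2/2}N^{-1/2}).
$$
Since $\PP(|\cY|>M)\ll10^{-N}$, this proves \eqref{cr2} for $V\ge0$. For negative $V$, use the estimate for the distribution function obtained with tilt $0$.
\end{proof}

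\subsection{Constructing large discrepancies}

\begin{prop}\label{maier}
Fix $0<\beta<1$ and $0<\eps<\beta/7k$. Suppose that $L\le y\le L^{O(1)}$, that $y^\beta L=o(\log X)$, and that $[y,2y]$ contains at least $y^\beta L$ primes not dividing $q$. Then
$$
\PP_X\big(\pm\Delta>H^{\beta/k-7\eps}\big)\ge\exp(-O(y^\beta L)).
$$
\end{prop}

\begin{proof}
Choose a set $\cP$ of these primes with
$$
U:=\sum_{p\in\cP}p^{-\beta}=\frac{(1+3\eps)L}{k\log y}+O(1).
$$
Their product $W$ satisfies $\log W\ll y^\beta L$. For $x\ge0$ put
$$
G(x)=\#\{1\le n\le x:\ p^k\nmid n\text{ for all }p\in\cP\}-x\prod_{p\in\cP}(1-p^{-k})=-\sum_{d\mid W}\mu(d)\{x/d^k\}.
$$
For $0<\Re z<1$ we have
$$
\int_0^\infty G(x)x^{-z-1}dx=\frac{\zeta(z)}z\prod_{p\in\cP}(1-p^{-kz}).
$$
At $kz=\beta$ the right side is $O(1)$. At $kz=\beta+i\pi/\log y$ we have $p^{-kz}=(-1+o(1))p^{-\beta}$. Since $\zeta(\beta/k)\ne0$, the right side then has modulus $e^{(1+o(1))U}$. Therefore, for each sign,
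\begin{equation}\label{mass}
\int_0^\infty\max(\pm G(x),0)\,x^{-\beta/k}\frac{dx}x\ge e^{(1+o(1))U}.
\end{equation}

We next locate this mass. Since $\{x\}\le\min(1,x)$,
\begin{equation}\label{Gup}
|G(x)|\le x^{\beta'/k}\exp\Big(\sum_{p\in\cP}p^{-\beta'}\Big)\qquad(0\le\beta'\le k).
\end{equation}
Write $x=y^{kU\lambda}$, and take $\beta'=\beta-(\log\tau)/\log y$ with $\tau=1+\eps$ or $\tau=1-\eps$. Then
$$
|G(x)|x^{-\beta/k}\le\exp\big(U(\tau-\lambda\log\tau+o(1))\big),
$$
uniformly in $\lambda$. As $\tau-\tau\log\tau<1$, the ranges $\lambda\ge1+\eps$ and $\lambda\le1-\eps$ contribute negligibly to \eqref{mass}. The remaining range lies in $[H^{1+\eps},H^{1+5\eps}]$, and its logarithmic length is $e^{o(U)}$. So it contains a point $x$ with $\pm G(x)\ge x^{\beta/k}$.

Write $x=x'+jH$ with $0\le x'<H$ and $j\le H^{5\eps}$ an integer. By \eqref{Gup}, $|G(x')|\le H^{\beta/k}e^U\le\frac12x^{\beta/k}$. Telescoping, we find $x_0\ge0$ with
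$$
\pm\big(G(x_0+H)-G(x_0)\big)\ge\tfrac12H^{\beta/k-5\eps}.
$$

Let $g$ be the indicator of the event that $\xi_p=-\lfloor x_0\rfloor$ for all $p\in\cP$. Averaging over the other coordinates gives
$$
\E(g\Delta)=W^{-k}\prod_{p\nmid qW}(1-p^{-k})\,\big(G(x_0+H)-G(x_0)+O(1)\big).
$$
Both $W$ and $H$ are $X^{o(1)}$. So Lemma \ref{transfer} yields $\pm\E_X(g\Delta)\ge W^{-k}H^{\beta/k-6\eps}$ and $\E_Xg\le2W^{-k}$. Since $|\Delta|\le2H$, the probability in the statement is at least $W^{-k}/2H$.
\end{proof}

\section{Proofs of results}\label{proofs}

\subsection{Proof of Theorem \ref{key}}
We prove (i) in a more general form. If $\TV(w)\le4$ and $\int|w|\le Y^k$ with $1\le Y\le D$, then
\begin{equation}\label{general}
\PP\big(|\Delta(w)|>Y^\alpha\exp(Ct^{1-\alpha}\log L)\big)\le2e^{-t}.
\end{equation}
Apply Lemma \ref{restricted} with $\cD=\emptyset$, $Z=Y$, $\beta=\alpha$ and $\Lambda=t^\alpha$. We have $\min(1,Y/sm)\le(Y/sm)^{\alpha+1/L}$ and
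$$
\sum_{p>t}p^{-2\alpha-2/L}\le t^{1-2\alpha}\sum_pp^{-1-2/L}\ll t^{1-2\alpha}\log L.
$$
Hence
$$
\Sigma\ll Y^\alpha\prod_{p\in B}(1+p^{-\alpha})\prod_{p>t}\big(1+\Lambda p^{-2\alpha-2/L}\big)^{1/2}\le Y^\alpha\exp(O(t^{1-\alpha}\log L)).
$$
Lemma \ref{pin}, applied for each fixed $u$, now gives \eqref{general}.

\smallskip
\emph{The decomposition.} For (ii), fix $\theta\le\eps/8$ small enough for Lemma \ref{count}, and take $Z$ and $\cD$ from \eqref{defD}. Fix a Schwartz function $\phi\ge0$ with integral $1$ and with $\widehat\phi$ supported in $[-1,1]$. Put $H'=H^{1-\theta}$, and let $w$ be the convolution of $w_0$ with $\phi(x/H')/H'$. Then
$$
\TV(w)\le2,\qquad\int|w|=H,\qquad\int|w-w_0|\ll H',
$$
and $\widehat w$ is supported in $[-1/H',1/H']$. Define
\begin{equation}\label{defS}
S=\sum_{d\in\cD}\mu(d)r_d(w),\qquad R=\Delta(w_0-w)+\big(\Delta(w)-S\big).
\end{equation}
Note that $|S|\le2Z\le H$ and $|R|\le3H$.

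\smallskip
\emph{The remainder.} Take $t=L^{2-\eps}$. By \eqref{general} with $\alpha=1/2$, we have $|\Delta(w_0-w)|\le D^{(1-\theta)/2+o(1)}$ outside an event of probability at most $2e^{-t}$.

For $\Delta(w)-S$ we use Lemma \ref{restricted} with $Y=D$, $\Lambda=\sqrt t$ and $\beta=1/2-\eps/8$. Since $t^{1-\beta}\le L^{1-\eps/4}$, the first term in that lemma is at most $D^{1/2-\eps/16+o(1)}$. To estimate $\Sigma$, put $\lambda=\eps\theta/8$. Then $p^\lambda\le L^{\eps/8}$ whenever $p$ is not large, and
$$
\one_{d\notin\cD}\le(d/Z)^{2\lambda}+(d^\flat/D^\theta)^{2\lambda}.
$$
Insert this with $d=smm'$. For both terms the sum over $m'$ is $\ll\sum m'^{\lambda-2}\ll1$. For the first term use $\min(1,D/sm)\le(D/sm)^{1/2+\lambda+1/L}$, and for the second use the exponent $1/2+1/L$. In both cases the contribution to $\Sigma$ is
\begin{align*}
&\ll D^{1/2-\theta\lambda}\prod_{p\in B}\big(1+L^{\eps/8}p^{-1/2}\big)\prod_p\big(1+\Lambda L^{\eps/4}p^{-1-2/L}\big)^{1/2}\\
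&\le D^{1/2-\theta\lambda}\exp\big(O(L^{1-\eps/4}\log L)\big).
\end{align*}
As $t/\Lambda=o(L)$, Lemma \ref{pin} proves \eqref{Rtail} for some small $\eta>0$.

Together with $|R|\le3H$, this gives
\begin{equation}\label{Rmom}
\E|R|^\ell\le2D^{(1/2-\eta)\ell}\qquad(1\le\ell\le L^{1-\eps}/2).
\end{equation}
The case $\ell=2$ and Lemma \ref{var} give the claim about $\sigma_S$, after decreasing $\eta$.

\smallskip
\emph{The main term.} For $\rho=a/d^k$ put $\chi_\rho=\exp(2\pi i\rho(u+x))$, where $x$ is any integer with $d^k\mid x-\xi$. This depends only on the rational number $\rho$ and the point $(u,\xi)$. Moreover $\chi_\rho\chi_{\rho'}=\chi_{\rho+\rho'}$ and $\E\chi_\rho=\one_{\rho=0}$. Poisson summation gives
$$
r_d(w)=d^{-k}\sum_{a\ne0}\widehat w(a/d^k)\chi_{a/d^k}.
$$
For $d\in\cD$, only terms with $|a|\le Z^k/H'=D^{2k\theta}$ occur. Each coefficient is at most $1/\pi|a|$ in modulus, since $\TV(w)\le2$. Collecting equal fractions, we obtain
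$$
S=\sum_{\rho\in\cR}c_\rho\chi_\rho,\qquad|c_\rho|\le\zeta(k)/\pi<1,\qquad\sigma_S^2=\sum_\rho c_\rho c_{-\rho}.
$$

Recall that $\He_\ell(x)=\sum_{\mathcal M}(-1)^{\#\mathcal M}x^{\ell-2\#\mathcal M}$, where $\mathcal M$ runs over the sets of disjoint pairs in $\{1,\dots,\ell\}$. There are at most $\ell^\ell$ such sets. It follows that
$$
\sigma_S^\ell\,\E\He_\ell(S/\sigma_S)=\sum_{\rho_1+\dots+\rho_\ell=0}c_{\rho_1}\cdots c_{\rho_\ell}\sum_{\substack{\mathcal M\\ \rho_i+\rho_j=0\text{ for all }\{i,j\}\in\mathcal M}}(-1)^{\#\mathcal M}.
$$
If the tuple has an isolated pair, adding or removing that pair reverses the sign, and the inner sum vanishes. So Lemma \ref{count} gives
$$
|\E\He_\ell(S/\sigma_S)|\le\big(\ell D^{1/2-1/2000}/\sigma_S\big)^\ell\le D^{-\ell/3000}
$$
for $\ell\le L^2$. This is \eqref{herm}. \qed

\subsection{Proofs of Theorems \ref{tails}, \ref{moments} and \ref{AP}}
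We treat intervals and progressions together, assuming $\omega(q)\le L$.

By \eqref{defS}, $S^i$ is a signed sum of at most $Z^i$ products of $i$ functions $r_d(w)$. Lemma \ref{transfer} applies to each product, with $G=4^i$ and $v\le Z^i$. Hence, if $i+j\le\ell$ and $H^\ell\le X^{\kappa/9}$, then
\begin{equation}\label{mixed}
\E_X(S^i\Delta^j)-\E(S^i\Delta^j)\ll H^{6\ell}X^{-\kappa}\le H^{-3\ell}.
\end{equation}
Let $N$ be the largest even integer not exceeding $\min(L^2,\kappa(\log X)/9L)$. From \eqref{mixed}, \eqref{herm} and \eqref{Rmom} we get
\begin{align}
|\E_X\He_\ell(S/\sigma_S)|&\le D^{-\ell/4000}&&(1\le\ell\le N),\label{hermX}\\
\E_XR^\ell&\le3D^{(1/2-\eta)\ell}&&(\ell\text{ even},\ \ell\le\min(N,L^{1-\eps}/2)).\label{RX}
\end{align}
In particular Lemma \ref{cramer} applies to $\pm S/\sigma_S$ under $\PP_X$, with $\tau=D^{-1/4000}$.

\smallskip
\emph{Theorem \ref{tails}(i).} If $N$ is bounded then so is $V$, and there is nothing to prove. Otherwise $V\le\sqrt N/500$, provided that $\delta$ is small. Markov's inequality and \eqref{RX}, with the largest permitted $\ell$, give
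$$
\PP_X(|R|>D^{1/2-\eta/2})\ll\exp\big(-c\min(NL,L^{2-\eps})\big)
$$
for some $c>0$. This is $O(\tail(V)/L)$, since $V^2\le\min(N,L^{2-2\eps})$.

Outside this event, the condition $\pm\Delta>V\sigma$ lies between two conditions $\pm S>V'\sigma_S$ with $V'=V+O(D^{-\eta/3})$. For these, $\tail(V')=\tail(V)(1+O(1/L))$. The result follows from \eqref{cr2}.

\smallskip
\emph{Theorem \ref{tails}(ii), upper bound.} If $\alpha=1/2$, use monotonicity in $V$ and apply part (i) at $L^{1-\eps_1}$, with $\eps_1$ arbitrarily small.

If $\alpha>1/2$, fix $1/2<\alpha'<\alpha$ and a small $\eps_1>0$, and put $t=L^{1/(1-\alpha')-\eps_1}$. Let $\ell$ be the largest even integer not exceeding $t/2L$. Theorem \ref{key}(i) and $|\Delta|\le2H$ give
$$
\E\Delta^\ell\le D^{(\alpha'+o(1))\ell}.
$$
Since $t=o(\log X)$, the same bound holds for $\E_X\Delta^\ell$ by \eqref{mixed}. So Markov's inequality gives
$$
\PP_X(|\Delta|>V\sigma)\le D^{-(\alpha-\alpha'-o(1))\ell}\le e^{-ct}
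$$
for some $c>0$. Now let $\alpha'\to\alpha$ and $\eps_1\to0$.

\smallskip
\emph{Theorem \ref{tails}(ii), lower bound.} Fix $\beta$ slightly larger than $\alpha$, and $0<\eps_1<(\beta-\alpha)/7k$. Put $y=L^{1/(1-\beta)+\eps_1}$, which is $o(\log X)$ if $\beta$ is close enough to $\alpha$. As $\omega(q)\le L$, the interval $[y,2y]$ contains $\gg y/\log y$ primes not dividing $q$, and this exceeds $y^\beta L$. Proposition \ref{maier} gives $\PP_X(\pm\Delta>V\sigma)\ge e^{-O(y)}$. Now let $\beta\to\alpha$.

\smallskip
\emph{Theorem \ref{moments}.} Take $\delta=\kappa/18$, and use the decomposition with $\eps/2$ in place of $\eps$. Let $\ell'$ be whichever of $\ell$ and $\ell+1$ is even. Then \eqref{hermX} holds up to order $\ell'$, and \eqref{RX} holds for $\ell'$.

By \eqref{cr1} and the estimate for $\sigma_S$, formula \eqref{mom} holds with $S$ in place of $\Delta$, and $\E_XS^{\ell'}\ll\sigma^{\ell'}\sqrt{\ell'!}$. With norms taken under $\PP_X$, H\"older's inequality gives
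$$
|\E_X\Delta^\ell-\E_XS^\ell|\le\ell\|R\|_{\ell'}\big(\|S\|_{\ell'}+\|R\|_{\ell'}\big)^{\ell-1}\ll D^{-\eta/2}\sigma^\ell\sqrt{\ell!}.
$$
This proves \eqref{mom}, with a new $\eta$.

For the last assertion, fix $\alpha>1/2$ with $1/(1-\alpha)<2+\eps$. For even $\ell\ge L^{1+\eps}$, Theorem \ref{tails}(ii) gives
$$
\E_X\Delta^\ell\ge D^{\alpha\ell}\exp\big(-L^{1/(1-\alpha)+o(1)}\big)=D^{(\alpha-o(1))\ell}.
$$
This suffices, because $\sigma\ll D^{1/2}$. \qed

\subsection{Proof of Theorem \ref{omega}}
Take $y=3\log X$. The logarithms of the primes in $[y,2y]$ sum to $(3+o(1))\log X$, and those dividing $q$ contribute at most $\log X$. So $\gg y/\log y$ of these primes do not divide $q$. For any fixed $0<\beta<1-\gamma$ we have
$$
y^\beta L=y^{\beta+\gamma+o(1)}=o(y/\log y).
$$
Thus Proposition \ref{maier} applies. For every small $\eps_1>0$, it shows that the event $\pm\Delta>H^{\beta/k-7\eps_1}$ has positive $\PP_X$-probability. Take $\beta$ close to $1-\gamma$ and $\eps_1$ small. \qed

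\begin{thebibliography}{99}

\bibitem{BK} T. F. Bloom and V. Kuperberg, \emph{Odd moments and adding fractions}, arXiv:2312.09021.

\bibitem{Croft} M. J. Croft, \emph{Square-free numbers in arithmetic progressions}, Proc. London Math. Soc. (3) \textbf{30} (1975).

\bibitem{vDT} W. van Doorn and T. Tao, \emph{Growth rates of sequences governed by the squarefree properties of their translates}, Acta Arith., online first.

\bibitem{Feller} W. Feller, \emph{An introduction to probability theory and its applications}, vol. II, 2nd ed., Wiley, 1971.

\bibitem{FGHM} J. Friedlander, A. Granville, A. Hildebrand and H. Maier, \emph{Oscillation theorems for primes in arithmetic progressions and for sifting functions}, J. Amer. Math. Soc. \textbf{4} (1991), 25--86.

\bibitem{GMR} O. Gorodetsky, A. P. Mangerel and B. Rodgers, \emph{Squarefrees are Gaussian in short intervals}, J. Reine Angew. Math. \textbf{795} (2023); arXiv:2112.12234.

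\bibitem{GMRR} O. Gorodetsky, K. Matom\"aki, M. Radziwi{\l}{\l} and B. Rodgers, \emph{On the variance of squarefree integers in short intervals and arithmetic progressions}, Geom. Funct. Anal. \textbf{31} (2021), 111--149.

\bibitem{GSchar} A. Granville and K. Soundararajan, \emph{Large character sums}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{GSunc} A. Granville and K. Soundararajan, \emph{An uncertainty principle for arithmetic sequences}, Ann. of Math. (2) \textbf{165} (2007).

\bibitem{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.

\bibitem{Hall1} R. R. Hall, \emph{Squarefree numbers on short intervals}, Mathematika \textbf{29} (1982).

\bibitem{Hall2} R. R. Hall, \emph{The distribution of squarefree numbers}, J. Reine Angew. Math. \textbf{394} (1989).

\bibitem{HS} M. Hausman and H. N. Shapiro, \emph{On the mean square distribution of primitive roots of unity}, Comm. Pure Appl. Math. \textbf{26} (1973).

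\bibitem{KLM} N. Keller, N. Lifshitz and O. Marcus, \emph{Sharp hypercontractivity for global functions}, arXiv:2307.01356.

\bibitem{LeBoudec} P. Le Boudec, \emph{On the distribution of squarefree integers in arithmetic progressions}, arXiv:1411.2360.

\bibitem{Maier} H. Maier, \emph{Primes in short intervals}, Michigan Math. J. \textbf{32} (1985).

\bibitem{MS} H. L. Montgomery and K. Soundararajan, \emph{Primes in short intervals}, Comm. Math. Phys. \textbf{252} (2004).

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. (2) \textbf{123} (1986).

\bibitem{Nunes} R. M. Nunes, \emph{Moments of the distribution of $k$-free numbers in short intervals and arithmetic progressions}, arXiv:2010.03696.

\end{thebibliography}

\end{document}
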